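\documentclass[12pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\B}{\mathsf B}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Sep}{\operatorname{Sep}}

\title[Bernoulli actions of locally compact groups]
{Locally compact groups of zero self-entropy have canonical Bernoulli actions of every entropy}
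\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct and classify Bernoulli actions of nondiscrete unimodular locally compact groups of zero self-entropy, with no amenability assumption. These groups include all noncompact connected unimodular Lie groups and $\mathrm{SL}_n$ over every local field. There is one Bernoulli action $\B_t$ for each $t\in(0,\infty]$, and $\B_\infty$ is the Poisson action. For sofic groups, $\B_t$ has entropy $t$ and completely positive entropy. For nonamenable groups, all the $\B_t$ factor onto each other. This answers a question of Bowen for these groups. The restriction of $\B_t$ to every lattice is a Bernoulli shift, so every Bernoulli shift of a lattice extends to the ambient group. The construction uses a branching process with infinite ancestry. An example shows that the self-entropy hypothesis cannot be omitted.
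\end{abstract}

\maketitle

\section{Introduction}

Bernoulli shifts form a scale against which other measure-preserving actions are measured. Ornstein proved that the entropy of the base classifies them over $\Z$ \cite{O1,O2}. He then showed that they embed in flows, and that there is exactly one Bernoulli flow of each entropy \cite{O3,O4}. Ornstein and Weiss developed an isomorphism theory for amenable groups. In the nondiscrete unimodular case they worked under a hypothesis called zero self-entropy \cite{OW}.

For countable groups, the scale survives without amenability. Bernoulli shifts with equal base entropy are isomorphic \cite{Stepin,BAlmost,Seward}. Over a sofic group, base entropy is an invariant \cite{BSofic}, and every nontrivial factor has positive entropy \cite{Kerr}. Over a nonamenable group, all Bernoulli shifts factor onto each other \cite{BInter}.

For a nondiscrete locally compact group $G$, independent variables cannot be placed at the elements of $G$. The usual substitute is the Poisson point process. When $G$ is noncompact, Poisson actions of all intensities are isomorphic \cite{Wilkens}. In the sofic entropy theory of Singh and Bowen \cite{Singh,BB,BLC} they have infinite entropy \cite{Singh}, and Liu recently proved that they have completely positive entropy \cite{Liu}. Thus they supply only the top of the scale.

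Bowen asked for the rest of it \cite[Section~8]{BLC}. He asked for a class of actions of a locally compact sofic group with the following properties. There should be exactly one member of each entropy above a threshold depending on the group. Each member should have completely positive entropy. Over an amenable group, members of larger entropy should factor onto those of smaller entropy. Over a nonamenable group, all members should factor onto each other. As far as we know, the question was open even for $\mathrm{SL}_2(\R)$.

In this paper, we answer it, with threshold zero, under the following version of the Ornstein--Weiss hypothesis. Let $G$ be a unimodular locally compact second countable (lcsc) group with a fixed Haar measure $m$. We say that $G$ has \emph{zero self-entropy} if, for every compact identity neighborhood $W$ and every $\delta>0$, there is a compact $F\subset G$ with
\begin{equation}\label{eq:SE}
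 m(F)\geq\delta^{-1},\qquad
 m\Bigl(\bigcap_{f\in F}fWf^{-1}\Bigr)\geq e^{-\delta m(F)}.
\end{equation}
The set $F$ need not be almost invariant. The condition holds if the identity component of $G$ is noncompact, or if $G$ is a nonamenable closed linear group over a local field. It passes to products with other unimodular groups.

We also need to say what Bernoulli means. Given a free ergodic action $Z$, place independent labels on a cross-section of $Z$, with entropy $t$ per unit volume. The resulting extension $Z[t]$ depends only on $t$. We call an action $X$ \emph{fibrewise Bernoulli of entropy $t$} if $Z\times X\cong Z[t]$ over $Z$, for every free ergodic $Z$. So $X$ becomes a field of independent labels as soon as we are given places to put them. Over a countable group, Bernoulli shifts have this property.

\begin{theorem}\label{thm:main}
Let $G$ be a nondiscrete unimodular lcsc group of zero self-entropy. Up to isomorphism, there is a unique family $(\B_t)_{0<t\leq\infty}$ of free ergodic probability-measure-preserving actions of $G$ such that
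\begin{enumerate}
\item $\B_s\times\B_t\cong\B_{s+t}$ for all $s,t$;
\item $\B_t$ is fibrewise Bernoulli of entropy $t$.
\end{enumerate}
This family has the following properties.
\begin{enumerate}[resume]
\item $\B_\infty$ is the Poisson action. Hence every $\B_t$ is a direct factor of the Poisson action.
\item For every lattice $\Gamma<G$, the restriction of $\B_t$ to $\Gamma$ is the Bernoulli shift of base entropy $t\,m(G/\Gamma)$.
\item For every sofic approximation $\Sigma$ of $G$, the action $\B_t$ has sofic entropy $t$ and completely positive entropy with respect to $\Sigma$.
\item $\B_t$ factors onto $\B_s$ whenever $s\leq t$. If $G$ is nonamenable, this holds for all $s$ and $t$.
\end{enumerate}
\end{theorem}

Part (4) extends Ornstein's embedding theorem from $\Z<\R$ to general lattices.

\begin{corollary}\label{cor:lattice}
Let $\Gamma$ be a lattice in a noncompact connected Lie group $G$, or in $G=\mathrm{SL}_n(k)$ with $n\geq2$ and $k$ a local field. Every nontrivial Bernoulli shift of $\Gamma$ is isomorphic to the restriction of a free action of $G$.
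\end{corollary}

For example, the $2$-shift of $\mathrm{SL}_n(\Z)$ extends to an action of $\mathrm{SL}_n(\R)$.

The main obstacle is existence. Locating the points of a Poisson process costs infinite entropy. A discrete set of possible locations avoids this cost, but that set must itself be located. We solve this problem by deferring it indefinitely. The points of generation $n$ are chosen from finitely many sites around the points of a much sparser generation $n+1$, and there is no last generation. Condition \eqref{eq:SE} makes the total cost small. We then build the same branching process from independent bits over an arbitrary free action, and show that the bits can be read back.

Uniqueness comes from exchanging Bernoulli extensions over a common factor, an idea due to Stepin and Bowen \cite{Stepin,BAlmost}. Complete positivity in (5) follows from (3) and Liu's theorem. For (6), we combine a linear construction of Bartholdi \cite{Bartholdi} with a halving argument.

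\medskip
\noindent\textbf{Organization of the paper.}
Section~2 treats Bernoulli extensions and proves the isomorphism theorem. Section~3 chooses the parameters of the branching process. Section~4 constructs the process and proves that it is fibrewise Bernoulli. Section~5 computes sofic entropy. Section~6 constructs factor maps over nonamenable groups. Section~7 proves the main theorem. Section~8 discusses the self-entropy hypothesis, and Appendix~A verifies it for the groups listed above.

\section{Grids and Bernoulli extensions}

Throughout, $G$ is a noncompact nondiscrete unimodular lcsc group. Actions are Borel and preserve a standard probability measure. We discard invariant null sets freely, and take equivariant maps to be strictly equivariant \cite[Proposition~B.5]{Zimmer}. Fix a proper left-invariant compatible metric on $G$, and write $U(r)$ for the open ball of radius $r$ about $e$. The Shannon entropy of a probability space is denoted by $H$; it is infinite unless the space is purely atomic. For a number $q\in[0,1]$, we write $H(q)$ for the entropy of $(q,1-q)$.

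The group acts on point configurations by left translation. The Poisson action is free and ergodic \cite{AM}.

\subsection{Grids}

A \emph{grid} over an action $Z$ is a Borel assignment $z\mapsto\Lambda(z)\subset G\times\N$ of countable sets, with $\Lambda(gz)=g\Lambda(z)$ and with finite intensity. The first coordinate $\bar y$ of a point $y$ is its \emph{position}. The second coordinate only allows several points to share a position. The \emph{intensity} $\iota(\Lambda)$ is the expected number of points per unit volume.

All subgrids, maps, orders and partitions of grids are understood to be Borel and equivariant. If $f\geq0$ is a function on a grid, $\langle f\rangle$ denotes its expected sum per unit volume. Since $G$ is unimodular, the mass transport principle holds. In particular, injections preserve intensity, and an injection between grids of equal intensity is onto.

\begin{lemma}\label{lem:grids}
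The following hold over a free ergodic action $Z$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There are grids of every intensity. A grid has subgrids of every smaller intensity. Two grids of equal intensity are in bijection.
\item A nonempty grid has a linear order, and a permutation all of whose cycles are infinite.
\item The nonempty finite subsets of a grid fall into countably many classes, each consisting of pairwise disjoint sets.
\item For every compact symmetric identity neighborhood $V$, there is a grid $Y\subset G$ such that the sets $yV$ are disjoint and the sets $yV^2$ cover $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
A grid corresponds to the cross-section $\{(z,i):(e,i)\in\Lambda(z)\}$, with its Palm measure. Cross-sections exist, and the orbit relation on a cross-section is countable, ergodic, aperiodic and measure preserving; see \cite[Section~4]{KPV}. Parts (a)--(c) are standard facts about such relations \cite{KM,Kechris}.

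For (d), take a nonempty grid and its right translates by a countable dense subset of $G$. By Borel coloring \cite{KM}, split each translate into countably many grids within which the sets $\bar yV$ are disjoint. Go through all these grids in sequence, and keep a point $y$ if $\bar yV$ misses the corresponding sets of the points kept earlier. The sets $yV^2$ of the kept points have closed and dense union.
\end{proof}

Given $Y$ as in (d) and a compact set $O\supset V^2$, define the \emph{cells}
\[
 Q_y:=yO\setminus\bigcup_{y'<y}y'O\qquad(y\in Y).
\]
They partition $G$. We have $\iota(Y)\leq1/m(V)$ and $\langle m(Q_y)\rangle=1$.

\subsection{Bernoulli extensions}

For a grid $\Lambda$ over $Z$ and a standard probability space $(A,p)$, let $Z[\Lambda,p]$ be the extension of $Z$ obtained by giving the points of $\Lambda(z)$ independent labels with law $p$. If $Z$ is free and ergodic, so is $Z[\Lambda,p]$. The next lemma is a form of the results on Bernoulli extensions of equivalence relations in \cite[Section~3]{BHI}.

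\begin{lemma}\label{lem:relative}
Let $Z$ be free and ergodic. Up to isomorphism over $Z$, the extension $Z[\Lambda,p]$ depends only on $t=\iota(\Lambda)H(p)$. Denote it by $Z[t]$. The fibre product over $Z$ of countably many extensions $Z[t_k]$ is $Z[\sum_kt_k]$.
\end{lemma}

\begin{proof}
If $H(p)=H(p')$, apply Ornstein's isomorphism \cite{O1,O2} along the cycles of the permutation in Lemma~\ref{lem:grids}(b). This gives $Z[\Lambda,p]\cong Z[\Lambda,p']$.

Fix a grid $\Lambda_0$ of intensity one. Split $\Lambda$ into countably many grids $\Lambda_k$ of intensities $1/n_k$, with $n_k\in\N$. Choose $p_k$ with $H(p_k)=H(p)/n_k$. Since $\Lambda_0$ is in bijection with $n_k$ copies of $\Lambda_k$,
\[
 Z[\Lambda_k,p]\cong Z[\Lambda_k,p_k^{\otimes n_k}]\cong Z[\Lambda_0,p_k].
\]
Thus $Z[\Lambda,p]\cong Z[\Lambda_0,\bigotimes_kp_k]$, and the last base has entropy $t$. Both claims follow.
\end{proof}

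If $Z'$ is a free ergodic extension of $Z$, we may form $Z'[t]$ using a grid over $Z$. Hence $Z'[t]\cong Z'\times_ZZ[t]$. In particular,
\begin{equation}\label{eq:add}
 Z[s][t]\cong Z[s+t]\quad\text{over }Z.
\end{equation}

\subsection{The isomorphism theorem}

\begin{definition}
Let $0<t\leq\infty$. An action $X$ is \emph{fibrewise Bernoulli of entropy $t$} if $Z\times X\cong Z[t]$ over $Z$ for every free ergodic $Z$. It is \emph{Bernoulli of entropy $t$} if it is a product of two free fibrewise Bernoulli actions whose entropies add up to $t$.
\end{definition}

A fibrewise Bernoulli action is ergodic, being a factor of $Z[t]$. By \eqref{eq:add}, a product of two fibrewise Bernoulli actions is fibrewise Bernoulli, and the entropies add. Thus Bernoulli actions are fibrewise Bernoulli.

\begin{theorem}\label{thm:iso}
Two Bernoulli actions of the same entropy are isomorphic.
\end{theorem}

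\begin{proof}
Let the actions be $X_1\times X_2$ and $X_1'\times X_2'$. Let the entropies of the factors be $s_1\leq s_2$ and $s_1'\leq s_2'$, with common sum $t$. If $t<\infty$, put $u=t-s_1-s_1'\geq0$. Otherwise put $u=\infty$. In both cases $s_2=s_1'+u$, and so
\[
 X_1\times X_2\cong X_1[s_2]\cong X_1[s_1'][u]\cong(X_1\times X_1')[u].
\]
The same argument applies to $X_1'\times X_2'$.
\end{proof}

\begin{proposition}\label{prop:poisson}
Every Poisson action of positive intensity is Bernoulli of infinite entropy.
\end{proposition}

\begin{proof}
Take cells $Q_y$ over a free ergodic $Z$. Haar measure has no atoms, so we can cut each cell into pieces according to the binary expansion of its volume. The pieces of volume $2^j$ form a grid. Identify each of them measurably with $[0,2^j]$. The restrictions of an independent Poisson process to the pieces are then independent labels, with a law depending only on $j$. These laws have infinite entropy. By Lemma~\ref{lem:relative}, the Poisson action is fibrewise Bernoulli of infinite entropy. By \cite{Wilkens}, it is isomorphic to the product of two Poisson actions.
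\end{proof}

\section{Choice of the branching parameters}

In this section and the next, $G$ has zero self-entropy.

\begin{lemma}\label{lem:D}
Let $W$ be an identity neighborhood, $K$ a compact set and $\delta>0$. There are a finite set $D\subset G$ and a compact symmetric identity neighborhood $V$ such that
\[
 |D|\geq\delta^{-1},\qquad m(V)\geq e^{-\delta|D|},\qquad d^{-1}V^3d\subset W\quad(d\in D),
\]
and $d^{-1}d'\notin K$ for all distinct $d,d'\in D$.
\end{lemma}

\begin{proof}
Enlarge $K$ to a compact symmetric identity neighborhood. Choose a compact symmetric identity neighborhood $W_0$ with $W_0^3\subset W$. Take $F$ from \eqref{eq:SE} for $W_0$ and $\delta/m(K)$, and put $V=\bigcap_{f\in F}fW_0f^{-1}$. Let $D$ be a maximal subset of $F$ with the stated separation. Then $F\subset DK$, so $|D|\geq m(F)/m(K)$.
\end{proof}

In the next lemma, $N_n$ is the intensity of the sites available to generation $n$, and $q_n$ is the probability that a site is occupied. The set $D_n$ lists the sites offered by a point of generation $n+1$. The number $\theta_n$ is an error tolerance.

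\begin{lemma}\label{lem:param}
Let $\eps>0$. For $n\geq1$ there are compact symmetric identity neighborhoods $V_n$, compact sets $O_n$ with $V_n^2\subset O_n\subset V_n^3$, finite sets $D_n\subset G$, numbers $N_n>0$, and numbers $q_n,\theta_n,r_n\in(0,1)$ with the following properties. Put
\[
 \lambda_n:=q_nN_n,\qquad
 \Omega_n(\delta):=q_n^{-1}\bigl(7+6N_nm(O_n)\bigr)\delta^{1/3}.
\]
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item $\sum_nN_nH(q_n)<\eps$.
\item $\lambda_{n+1}|D_n|=N_n$, and $N_{n+1}/N_n$ is an integer.
\item $1/m(V_n)\leq\theta_n^2N_n$, $\;q_n\leq\theta_n$, $\;\theta_{n+1}\leq\theta_n/4$, and $r_{n+1}\leq r_n/2$.
\item $w^{-1}O_{n+1}w\subset U(r_n)$ for all $k\leq n$ and $w\in D_n\cdots D_k$.
\item $d^{-1}d'\notin V_n^6$ for distinct $d,d'\in D_n$. For $k\leq n$, distinct words in $D_n\times\dots\times D_k$ have products at distance at least $1$.
\item The set of $g$ for which $gU(2r_n)$ meets both $O_n$ and its complement has measure at most $\theta_{n+1}m(V_n)$. Also $\lambda_{n+1}m(O_nU(1))\leq\theta_{n+1}$.
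\item $22N_n^2m(O_n)\theta_{n+1}\leq\theta_n\lambda_n$, and $\Omega_k\circ\dots\circ\Omega_n(4\theta_{n+1})\leq1/n$ for $k\leq n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We always take $O_n$ to have null boundary. A suitable level set of a continuous function has this property. Choose $V_1$ and $\theta_1$ arbitrarily, then $N_1$ large, and then $q_1$ small.

Suppose that $V_n,O_n,N_n,q_n,\theta_n$ and all earlier data are chosen. First choose $\theta_{n+1}\leq\theta_n/4$ to satisfy (P7). Next choose $r_n$, at most half of its predecessor, to satisfy the first part of (P6). Put
\[
 E:=\{e\}\cup\bigcup_{k<n}D_{n-1}\cdots D_k.
\]
Apply Lemma~\ref{lem:D} with a small $\delta$, with $W=\bigcap_{w\in E}wU(r_n)w^{-1}$, and with a compact $K$ containing $V_n^6\cup EU(1)E^{-1}$. Call the results $D_n$ and $V_{n+1}$. They satisfy (P4) and (P5).

Put $\lambda_{n+1}=N_n/|D_n|$. Let $N_{n+1}$ be the least multiple of $N_n$ which is at least
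\[
 \max\bigl\{\theta_{n+1}^{-2}/m(V_{n+1}),\ \lambda_{n+1}/\theta_{n+1}\bigr\},
\]
and put $q_{n+1}=\lambda_{n+1}/N_{n+1}$. This gives (P2) and (P3). Moreover, $\log(1/q_{n+1})\leq\delta|D_n|+\log|D_n|+C$, with $C$ independent of $\delta$. Since $H(q)\leq q(1+\log(1/q))$,
\[
 N_{n+1}H(q_{n+1})\leq N_n\Bigl(\delta+\frac{\log|D_n|+C+1}{|D_n|}\Bigr).
\]
As $\delta\to0$, the right-hand side and $\lambda_{n+1}$ tend to zero. So we can arrange (P1) and the second part of (P6).
\end{proof}

\section{The branching construction}

Fix parameters as in Lemma~\ref{lem:param}, and put $t_0:=\sum_nN_nH(q_n)$. The \emph{branching rule} is as follows. A point $g$ of generation $n+1$ has a child at $gd$ with probability $q_n$, independently for all $g$ and all $d\in D_n$.

Now fix a free ergodic action $Z$. The parameters were chosen without reference to $Z$, and every estimate below is uniform in $Z$.

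\subsection{Independent bits over a free action}

Let $Y_n$ be the grid of Lemma~\ref{lem:grids}(d) for $V_n$. Let $Q_y\subset yO_n$, $y\in Y_n$, be its cells, which we call the \emph{$n$-cells}. By (P3),
\begin{equation}\label{eq:Y}
 \iota(Y_n)\leq\theta_n^2N_n.
\end{equation}
Call $g\in G$ \emph{$n$-deep} if $gU(2r_n)$ lies in a single $n$-cell. If $g$ is not $n$-deep, then $gU(2r_n)$ meets both $yO_n$ and its complement for some $y\in Y_n$. By (P6),
\begin{equation}\label{eq:deep}
 \text{the points which are not $n$-deep have density at most }\theta_{n+1}.
\end{equation}

We define a grid $\Lambda_n$ of intensity $N_n$. At each $y\in Y_n$, place an ordered list of $\lfloor N_nm(Q_y)\rfloor$ points. We call them \emph{regular}, and say that they belong to $Q_y$. Add arbitrary \emph{extra} points to bring the intensity up to $N_n$. By \eqref{eq:Y}, the extra points have intensity at most $\theta_n^2N_n$.

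Keep each point of each $\Lambda_n$ independently with probability $q_n$. Let $R_n\subset\Lambda_n$ be the set of kept points, so that $\iota(R_n)=\lambda_n$. By Lemma~\ref{lem:relative}, the action $S$ on the data $(z,R_1,R_2,\dots)$ satisfies
\[
 S\cong Z[t_0]\quad\text{over }Z.
\]

The \emph{candidates} of level $n$ form the grid $C_n:=R_{n+1}\times D_n$. The candidate $(x,d)$ has position $\bar xd$ and \emph{label} $d$. By (P2), $\iota(C_n)=N_n=\iota(\Lambda_n)$.

\subsection{A stable matching}

We construct a bijection $\beta_n:\Lambda_n\to C_n$ which depends only on $(z,R_{n+1})$. It should move most points very little, and it should change little when $R_{n+1}$ changes little.

We begin with a partial matching $\alpha_n$. Fix an order on $D_n$. In each $n$-cell, list the candidates in order of their labels, breaking ties by a fixed order on $\Lambda_{n+1}$. Send the $k$th regular point of the cell to its $k$th candidate, whenever both exist. Call the points in the domain of $\alpha_n$ \emph{good}, and the other points of $\Lambda_n$ \emph{bad}.

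\begin{lemma}\label{lem:bad}
The bad points of $\Lambda_n$ have intensity at most $3\theta_nN_n$.
\end{lemma}

\begin{proof}
Let $c_y$ be the number of candidates in $Q_y$, and put $\bar c_y=\E(c_y\mid z)$. By (P5), each point of $\Lambda_{n+1}$ offers at most one candidate to $Q_y$. So, given $z$, the number $c_y$ is a sum of independent indicators, and its variance is at most $\bar c_y$. By Cauchy--Schwarz and \eqref{eq:Y},
\[
 \langle|c_y-\bar c_y|\rangle\leq\langle\bar c_y^{\,1/2}\rangle\leq(\iota(Y_n)N_n)^{1/2}\leq\theta_nN_n.
\]

Given $z$, the mean measure of $R_{n+1}$ differs from
\[
 \lambda_{n+1}\sum_{y'\in Y_{n+1}}m(Q_{y'})\delta_{y'}
\]
by total variation at most $2\theta_{n+1}^2\lambda_{n+1}$ per unit volume. If $g\in Q_{y'}$ and $d\in D_n$, then $gd$ and $y'd$ are at distance less than $r_n$, by (P4). So they lie in the same $n$-cell whenever $gd$ is $n$-deep. Sum over $d$, and use \eqref{eq:deep} and the right invariance of $m$. This gives
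\[
 \langle|\bar c_y-N_nm(Q_y)|\rangle\leq2(\theta_{n+1}^2+\theta_{n+1})N_n\leq\theta_nN_n.
\]
The number of bad regular points of $Q_y$ is at most $|c_y-N_nm(Q_y)|$. Adding the extra points proves the lemma.
\end{proof}

The bad points must also be matched. An arbitrary completion of $\alpha_n$ would not suffice, because its stability would depend on $Z$.

\begin{proposition}\label{prop:stable}
There is a bijection $\beta_n:\Lambda_n\to C_n$ which extends $\alpha_n$, depends only on $(z,R_{n+1})$, and has the following property. Take any invariant coupling of two copies of $S$ over $Z$, and use primes for the second copy. If $\iota(R_{n+1}\triangle R_{n+1}')\leq\delta\lambda_{n+1}$, then
\[
 \iota\{x\in\Lambda_n:\beta_n(x)\neq\beta_n'(x)\}\leq3\bigl(1+N_nm(O_n)\bigr)\delta^{1/3}N_n.
\]
\end{proposition}

\begin{proof}
We may assume $0<\delta\leq1$. We first construct a bijection $\gamma:\Lambda_n\to C_n$ which ignores positions.

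By (P2) and Lemma~\ref{lem:grids}(a), there is a map $\Lambda_{n+1}\to\Lambda_n$ whose fibres all have size $N_{n+1}/N_n$. By repeated halving, there are nested partitions of $\Lambda_n$ into blocks of sizes $2^j$, $j\geq0$. These choices depend only on $z$. Assign each candidate $(x,d)$ to the blocks containing the image of $x$. The number of candidates assigned to a block of size $2^j$ has mean $2^j$ and variance at most $2^j|D_n|$.

In round $j$, within each block of size $2^j$, match as many of the remaining points and candidates as possible, using fixed orders. After this round, the unmatched points have intensity at most $(|D_n|2^{-j})^{1/2}N_n$. The unmatched candidates have the same intensity. Hence the rounds define a bijection $\gamma$.

The first $j$ rounds in a block of size $2^j$ depend only on the candidates assigned to it. Therefore
\[
 \iota\{\gamma\neq\gamma'\}\leq\Bigl((|D_n|2^{-j})^{1/2}+\frac{\delta2^j}{|D_n|}\Bigr)N_n.
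\]
Taking $2^j/|D_n|\in[\delta^{-2/3},2\delta^{-2/3}]$ gives $\iota\{\gamma\neq\gamma'\}\leq3\delta^{1/3}N_n$.

Next, $\iota(C_n\triangle C_n')\leq\delta N_n$, and each cell has at most $N_nm(O_n)$ regular points. Counting a difference of domains as a disagreement, we get
\[
 \iota\{\alpha_n\neq\alpha_n'\}\leq\delta N_n^2m(O_n).
\]
The inverse maps disagree on a set of at most twice this intensity.

We now complete $\alpha_n$ along alternating paths. For a bad point $x_0$, put $x_{i+1}=\alpha_n^{-1}(\gamma(x_i))$ for as long as this is defined. The partial map $\alpha_n^{-1}\gamma$ is injective and takes only good values. So these paths have no repetitions and are pairwise disjoint. By mass transport, they are finite. If $x_\ell$ is the last point, put $\beta_n(x_0)=\gamma(x_\ell)$. The resulting extension of $\alpha_n$ is injective, and hence bijective.

Suppose that $\beta_n(x)\neq\beta_n'(x)$. Then either $\alpha_n(x)\neq\alpha_n'(x)$, or $x$ is bad in both copies and its path meets a disagreement of $\gamma$ or of $\alpha_n^{-1}$. The paths are disjoint, so each disagreement is used at most once. The total intensity is at most $3\delta N_n^2m(O_n)+3\delta^{1/3}N_n$.
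\end{proof}

\subsection{The limit process}

For $x\in\Lambda_n$, define its \emph{ancestors} $x_j\in R_j$, $j>n$, by
\[
 x_n=x,\qquad\beta_j(x_j)=(x_{j+1},d_j)\quad(j\geq n).
\]
The set $R_n$ is independent of $(R_j)_{j>n}$ given $z$, and $\beta_n$ depends only on $(z,R_{n+1})$. So, given $(z,R_j,R_{j+1},\dots)$, the labelled trees of kept descendants of the points of $R_j$ are independent and follow the branching rule. By (P2), a point of $R_j$ has on average $N_n/\lambda_j$ descendants in $\Lambda_n$ and $\lambda_n/\lambda_j$ descendants in $R_n$.

For $j\geq n$, put
\[
 P_j(x):=\bar x_jd_{j-1}\cdots d_n.
\]
Thus $P_{n+1}(x)$ is the position of the candidate $\beta_n(x)$. If $j>n$ and $x_j$ is good, then $\bar x_{j+1}d_j\in\bar x_jO_j$. By (P4), the points $P_j(x)$ and $P_{j+1}(x)$ are then at distance less than $r_{j-1}$.

By Lemma~\ref{lem:bad} and independence, the bad points of $R_j$ have intensity at most $3\theta_j\lambda_j$. So the points $x\in\Lambda_n$ with $x_j$ bad have intensity at most $3\theta_jN_n$. The Borel--Cantelli lemma shows that
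\[
 P(x):=\lim_jP_j(x)
\]
exists. Moreover $P(x)=P(x_{n+1})d_n$, and for $j>n$,
\begin{equation}\label{eq:move}
 \iota\bigl\{x\in\Lambda_n:\operatorname{dist}(P_j(x),P(x))\geq2r_{j-1}\bigr\}\leq4\theta_jN_n.
\end{equation}
Let $\Pi_n:=\sum_{x\in R_n}\delta_{P(x)}$. It has intensity $\lambda_n$. The limit positions of all points of $\Lambda_n$ form the configuration $\Pi_{n+1}D_n$, counted with multiplicity.

\begin{proposition}\label{prop:law}
The sequence $(\Pi_n)_{n\geq1}$ is independent of $z$, and its law does not depend on $Z$. Almost surely, the configurations $\Pi_{n+1}D_n$ have no multiple points.
\end{proposition}

\begin{proof}
Fix $j$. A Bernoulli variable and a Poisson variable of mean $q$ can be coupled with expected difference at most $q^2$. So the number of kept regular points of a $j$-cell $Q_y$ can be coupled with a Poisson variable of mean $\lambda_jm(Q_y)$, with expected difference at most $N_jm(Q_y)q_j^2+q_j$. Do this independently in each cell, using additional random labels, and place that many independent uniform points in the cell.

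The new points form a Poisson process of intensity $\lambda_j$ which is independent of $z$. Match them with kept regular points of the same cell, as far as possible. By (P3) and \eqref{eq:Y}, the unmatched points of the two processes have total intensity at most $3\theta_j\lambda_j$. Give each matched Poisson point the tree of its partner, and give the other Poisson points independent trees. We obtain generations $\Pi_n^{(j)}$, $n\leq j$, of a branching process started from a Poisson process. They are independent of $z$, and their law does not depend on $Z$.

Fix $n<j$. By (P4) and \eqref{eq:move}, there is a partial matching of $\Pi_n^{(j)}$ with $\Pi_n$ which moves points by less than $3r_{j-1}$ and omits a set of intensity $O(\theta_jN_n)$. Hence
\[
 \E\bigl|\Pi_n^{(j)}(f)-\Pi_n(f)\bigr|\longrightarrow0\qquad(j\to\infty,\ f\in C_c(G)).
\]
This proves the first assertion.

By (P5), two points of $\Pi_{n+1}^{(j)}D_n$ with the same Poisson ancestor are at distance at least $1$. Let $F$ be open and precompact, and let $r<1$. Count the ordered pairs of points at distance less than $r$ whose first point lies in $F$. Such a pair has two distinct Poisson ancestors, so the expected count is at most $N_n^2m(F)m(U(r))$. The count is lower semicontinuous in the vague topology, so the same bound holds for $\Pi_{n+1}D_n$. Since $G$ is nondiscrete, $m(U(r))\to0$ as $r\to0$.
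\end{proof}

Let $X_0$ be the action of $G$ on sequences of configurations, with the law of $(\Pi_n)_{n\geq1}$. We have constructed a factor map $S\to Z\times X_0$ over $Z$.

\subsection{Recovering the bits}

\begin{proposition}\label{prop:recover}
The map $S\to Z\times X_0$ is an isomorphism. Hence $X_0$ is fibrewise Bernoulli of entropy $t_0$.
\end{proposition}

\begin{proof}
Take two copies of $S$ which are conditionally independent over $Z\times X_0$. It is enough to prove that $R_n=R_n'$ for all $n$.

By Proposition~\ref{prop:law}, the maps $P:R_n\to\Pi_n$ and $P':R_n'\to\Pi_n$ are bijections. Put $\sigma_n=(P')^{-1}P:R_n\to R_n'$. A point of $\Pi_n$ has only one representation $gd$ with $g\in\Pi_{n+1}$ and $d\in D_n$. Therefore, for $x\in R_n$,
\begin{equation}\label{eq:sigma}
 \beta_n(x)=(y,d)\quad\Longrightarrow\quad\beta_n'(\sigma_nx)=(\sigma_{n+1}y,d).
\end{equation}
Define
\[
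 e_n:=\lambda_n^{-1}\,\iota\{x\in R_n:\sigma_nx\neq x\}.
\]
Then $\iota(R_n\triangle R_n')\leq2e_n\lambda_n$. We prove two estimates.

\emph{First estimate: $e_n\leq\Omega_n(e_{n+1})$.}
Let $x\in R_n$ and $\beta_n(x)=(y,d)$. If $\sigma_{n+1}y=y$ and $\beta_n'(x)=\beta_n(x)$, then \eqref{eq:sigma} gives $\sigma_nx=x$. By Proposition~\ref{prop:stable},
\[
 e_n\lambda_n\leq e_{n+1}N_n+3\bigl(1+N_nm(O_n)\bigr)(2e_{n+1})^{1/3}N_n\leq\lambda_n\Omega_n(e_{n+1}).
\]

\emph{Second estimate: $e_n\leq4\theta_n$.}
Say that a candidate $(y,d)\in C_n$ \emph{crosses} if its position $\bar yd$ and its limit position $P(y)d$ lie in different $n$-cells. The configuration $\Pi_{n+1}D_n$ is independent of $z$. So, by \eqref{eq:deep}, its points which are not $n$-deep have intensity at most $\theta_{n+1}N_n$. Together with \eqref{eq:move} for $j=n+1$, this shows that the crossing candidates have intensity at most $5\theta_{n+1}N_n$. Declare the two cells of each crossing candidate, in either copy, to be \emph{spoiled}. These cells have intensity at most $20\theta_{n+1}N_n$.

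Also declare a cell spoiled if it contains two candidates of the first copy with the same label. The candidates offered by extra points have intensity at most $\theta_{n+1}^2N_n$. Given $z$, the expected number of other candidates with label $d$ in $Q_y$ is at most
\[
 \lambda_{n+1}\sum_{y'\in Y_{n+1}:\,y'd\in Q_y}m(Q_{y'})\leq\lambda_{n+1}m(O_nU(1))\leq\theta_{n+1}.
\]
Here we used (P6), and the fact that the sets $Q_{y'}d$ are disjoint and lie in $yO_nU(1)$ by (P4). By independence, the pairs of such candidates with a common cell and label have intensity at most $\theta_{n+1}N_n$.

In total, the spoiled cells have intensity at most $22\theta_{n+1}N_n$. By (P7), their regular points have intensity at most $\theta_n\lambda_n$.

In an unspoiled cell, $(y,d)\mapsto(\sigma_{n+1}y,d)$ is a bijection between the candidates of the two copies. Their labels are distinct, so it preserves their order. Let $x\in R_n$ be a good point of such a cell, and write $\beta_n(x)=(y,d)$. Then $\beta_n'(x)=(\sigma_{n+1}y,d)$, and \eqref{eq:sigma} gives $\sigma_nx=x$. The bad points of $R_n$ have intensity at most $3\theta_n\lambda_n$. This proves the second estimate.

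Combining the two estimates with (P7), we get, for all $n\geq k$,
\[
 e_k\leq\Omega_k\circ\dots\circ\Omega_n(4\theta_{n+1})\leq1/n.
\]
Thus $e_k=0$ for every $k$.
\end{proof}

\begin{corollary}\label{cor:exist}
For every $t\in(0,\infty]$, there is a free fibrewise Bernoulli action of entropy $t$.
\end{corollary}

\begin{proof}
Choose the parameters so that $t_0<t$. Choose $p$ with $\lambda_1H(p)=t-t_0$, and put $X=X_0[\Pi_1,p]$. For free ergodic $Z$,
\[
 Z\times X=(Z\times X_0)[\Pi_1,p]\cong Z[t_0][t-t_0]\cong Z[t].
\]
Since $X_0$ is ergodic, $\Pi_1$ is almost surely nonempty, and hence infinite. Its stabilizer acts freely on it and is therefore countable. A nontrivial element of this stabilizer preserves the labels with probability zero. So $X$ is free.
\end{proof}

\section{Sofic entropy of fibrewise Bernoulli actions}

We recall the definition from \cite{BB,BLC}, in the form given in \cite[Sections~2--3 and Appendix~A]{Liu}. A sofic approximation $\Sigma=(M_i)$ consists of spaces of finite volume $v_i$ with partial $G$-actions. For each compact $K\subset G$, the following holds for a proportion $1-o(1)$ of the points $u\in M_i$. The map $g\mapsto g.u$ is injective and measure preserving on $K$, and $g.(h.u)=(gh).u$ for $g,h\in K$. Since $G$ is noncompact, $v_i\to\infty$.

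Represent an action by a continuous action on a compact metric space $(X,\rho)$, with $\rho\leq1$ and invariant measure $\mu$. For maps $M_i\to X$, let $\rho_i$ be the average of $\rho$ over $M_i$. Let $L$ be a precompact open identity neighborhood, $\delta>0$, and $\cO$ a weak-star neighborhood of $\mu$. The set $\Map_i(L,\delta,\cO)$ of \emph{microstates} consists of the maps $\varphi:M_i\to X$ with empirical measure in $\cO$ for which $\rho(\varphi(g.u),g\varphi(u))$ has average less than $\delta$ over $L\times M_i$. Undefined terms count as $1$. The entropy is
\[
 h_\Sigma(X)=\sup_{\eps>0}\ \inf_{L,\delta,\cO}\ \limsup_{i\to\infty}\frac1{v_i}\log\Sep_\eps\bigl(\Map_i(L,\delta,\cO),\rho_i\bigr),
\]
where $\Sep_\eps$ is the supremum of the sizes of $\eps$-separated subsets. It does not depend on the compact model.

\begin{proposition}\label{prop:entropy}
If $X$ is fibrewise Bernoulli of entropy $t<\infty$, then $h_\Sigma(X)=t$.
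\end{proposition}

\begin{proof}
Let $\omega$ be a Poisson process of intensity one, independent of $x\in X$. Choose a finite probability space $(A,p)$ with $H(p)=t$. Apply the hypothesis over the Poisson action, with $\omega$ itself as the grid. It identifies $(\omega,x)$ with a labelled configuration $\hat\omega$ whose labels are independent with law $p$. Write $x=\xi(\hat\omega)$, and write the label of $g\in\omega$ as $\kappa(g^{-1}\omega,g^{-1}x)$.

We use two kinds of approximation. The map $\xi$ is a limit in probability of maps $\xi'$ which depend only on $\hat\omega$ in a compact window. The map $\kappa$ is a limit, in probability for the Palm law $(\omega\cup\{e\},x)$, of maps $\kappa'$ which depend only on $\omega$ in a compact window and on the cell of $x$ in a finite partition $\cP$ with $\mu$-null boundaries.

Let $\Xi$ be a Poisson process of intensity one on $M_i$. Its \emph{view} from $u$ is $\Xi_u=\{g:g^{-1}.u\in\Xi\}$, and labelled views are defined in the same way. We only use views in fixed compact windows. Outside a set of points $u$ of volume $o(v_i)$, these views have the Poisson law and satisfy $\Xi_{g.u}=g\Xi_u$ for $g$ in any fixed compact set. On the exceptional set, we make arbitrary choices in the definitions below.

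\emph{Upper bound.}
Fix $\eps>0$ and a small $\eta>0$. Choose $\xi'$, with window $K$, such that $\E\rho(\xi',\xi)\leq\eps\eta/3$. Then choose $\kappa'$ with error probability at most $\min\{\eta,\eps\eta/(3m(K))\}$. Given $\varphi:M_i\to X$, label each $y\in\Xi$ by
\[
 c_y:=\kappa'(\Xi_y,\varphi(y)).
\]
Let $\hat\varphi(u)$ be the value of $\xi'$ on the labelled view from $u$. We claim that, for sufficiently restrictive $(L,\delta,\cO)$ and large $i$, every microstate $\varphi$ satisfies
\begin{equation}\label{eq:code}
 \E\rho_i(\varphi,\hat\varphi)\leq\eps\eta,\qquad
 \bigl|v_i^{-1}\E\#\{y:c_y=a\}-p(a)\bigr|\leq2\eta\quad(a\in A).
\end{equation}

To see this, fix $L\supset K^{-1}$ and take microstates $\varphi_i$ with $\delta\to0$, $\cO$ shrinking to $\mu$, and $i\to\infty$. Let $u$ be uniform in $M_i$. The law of $\varphi_i(u)$ tends to $\mu$, and the view $\Xi_u$ is asymptotically an independent Poisson process. Approximate equivariance and the null boundaries of $\cP$ give the following with probability tending to one: for every $g\in\Xi_u\cap K$, the points $\varphi_i(g^{-1}.u)$ and $g^{-1}\varphi_i(u)$ lie in the same cell. On this event, $\hat\varphi_i(u)$ is obtained by applying $\xi'$ to the labels $\kappa'(g^{-1}\Xi_u,g^{-1}\varphi_i(u))$. For a fixed view, this is a $\mu$-almost everywhere continuous function of $\varphi_i(u)$. So the limit of $\E\rho_i(\varphi_i,\hat\varphi_i)$ is the corresponding error for $(\omega,x)$, which is at most $2\eps\eta/3$. The second part of \eqref{eq:code} follows in the same way from the Mecke formula.

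Let $\mathcal F$ be a finite $\eps$-separated set of microstates. Choose $\varphi$ uniformly from $\mathcal F$, independently of $\Xi$. By \eqref{eq:code} and Markov's inequality, $\rho_i(\varphi,\hat\varphi)\leq\eps/2$ with probability at least $1-2\eta$. In that case $(\Xi,c)$ determines $\varphi$. Fano's inequality and the concavity of entropy give
\[
 (1-2\eta)\log|\mathcal F|-\log2\leq H(c\mid\Xi)\leq v_iH(\bar p),
\]
where $\bar p(a)=v_i^{-1}\E\#\{y:c_y=a\}$. Letting $\eta\to0$ proves $h_\Sigma(X)\leq t$.

\emph{Lower bound.}
Fix $0<\eta<1/12$, a map $\kappa'$ with error probability at most $\eta$, and a compact identity neighborhood $V$. Let $\Phi_r(\hat\omega,x)$ count the points $g\in\omega\cap V$ whose label differs from $\kappa'(g^{-1}\omega,g^{-1}x')$ for some $x'$ with $\rho(x,x')<r$. Since $\cP$ has null boundaries, there is $r>0$ with $\E\Phi_{2r}(\hat\omega,\xi(\hat\omega))\leq2\eta m(V)$. So every sufficiently accurate $\xi'$ satisfies
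\begin{equation}\label{eq:Phi}
 \E\Phi_r(\hat\omega,\xi'(\hat\omega))\leq3\eta m(V).
\end{equation}
Choose $\eps>0$ with $(\eps/r)\bigl(m(V)+m(V)^2\bigr)\leq\eta^2m(V)^2$. This choice does not involve $\xi'$.

Now fix $(L,\delta,\cO)$. Give the points of $\Xi$ independent labels $c_y$ with law $p$, and let $\varphi(u)$ be the value of $\xi'$ on the labelled view from $u$. The expected equivariance error of $\varphi$ tends to the average of $\E\rho(\xi'(g\hat\omega),g\xi'(\hat\omega))$ over $g\in L$. This is small when $\xi'$ is accurate. For $f\in C(X)$, the average of $f\circ\varphi$ has mean tending to $\E f(\xi')$. Its variance tends to zero, because disjoint windows are independent and $v_i\to\infty$. So we can choose $\xi'$ satisfying \eqref{eq:Phi} such that, for large $i$, the map $\varphi$ is a microstate with probability at least $1-\eta$.

We may assume that the separation number at scale $\eps$ is finite. Let $\mathcal F$ be a maximal $\eps$-separated set of microstates. If $\varphi$ is a microstate, let $\psi$ be the first member of $\mathcal F$ with $\rho_i(\varphi,\psi)\leq\eps$. Otherwise let $\psi$ be an additional symbol. From $(\Xi,\psi)$, we guess $c_y$ to be
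\[
 \kappa'\bigl(\Xi_y,g^{-1}\psi(g.y)\bigr),
\]
with $g$ uniform in $V$.

We bound the expected number of wrong guesses by substituting $u=g.y$, so that $g\in\Xi_u\cap V$. By \eqref{eq:Phi}, the points $u$ with $\rho(\varphi(u),\psi(u))<r$ contribute at most $3\eta v_i+o(v_i)$. The other points have volume at most $\eps v_i/r$. By Cauchy--Schwarz and the choice of $\eps$, they contribute at most $\eta v_i+o(v_i)$. The event that $\varphi$ is not a microstate contributes at most $\eta v_i+o(v_i)$. So the total is at most $6\eta v_i$ for large $i$.

Apply Fano's inequality to each label and use concavity. Since $H(c\mid\Xi)=tv_i$, we get
\[
 \log(|\mathcal F|+1)\geq H(c\mid\Xi)-H(c\mid\Xi,\psi)\geq v_i\bigl(t-H(6\eta)-6\eta\log|A|\bigr).
\]
The scale $\eps$ does not depend on $(L,\delta,\cO)$. Letting $\eta\to0$ proves $h_\Sigma(X)\geq t$.
\end{proof}

\section{Factor maps over nonamenable groups}

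In this section, $G$ is nonamenable and $Z$ is free and ergodic. An \emph{independent system} consists of two grids $I$ and $J$ over $Z$, together with linearly independent, finitely supported vectors $f_j\in\F_2^I$, $j\in J$. If the points of $I$ carry independent fair bits, then so do the points of $J$ under the parities $f_j$. Thus an independent system gives a factor map over $Z$,
\[
 Z[\iota(I)\log2]\longrightarrow Z[\iota(J)\log2].
\]
The first lemma adapts Bartholdi's construction of cellular automata \cite{Bartholdi} to grids.

\begin{lemma}\label{lem:double}
There is an independent system with $\iota(J)=2\iota(I)>0$.
\end{lemma}

\begin{proof}
Take $V$ and $Y$ as in Lemma~\ref{lem:grids}(d). By nonamenability, there are a compact symmetric identity neighborhood $C$ and a number $c>1$ such that $m(FC)\geq c\,m(F)$ for all compact $F$. Call $y,y'\in Y$ neighbors if $y^{-1}y'\in V^2C^kV^2$. Every point has at most $\Delta=e^{O(k)}$ neighbors. For finite $F\subset Y$, the set $\mathcal N(F)$ of its neighbors satisfies $FVC^k\subset\mathcal N(F)V^2$. So $|\mathcal N(F)|\geq c^k|F|m(V)/m(V^2)$. For large $k$, this gives
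\[
 |\mathcal N(F)|\geq12(2+\log_2\Delta)|F|.
\]

Choose $j$ uniformly from $\{0,\dots,\lceil\log_2\Delta\rceil\}$. Then put each element of $\{1,\dots,\Delta\}$ in a set $T$, independently with probability $2^{-j}$. If $2^{j-1}<|E|\leq2^j$, the conditional probability that $|T\cap E|=1$ is at least $1/6$. All these probabilities are rational. So there is a finite multiset $\cT$ of subsets such that every nonempty $E\subset\{1,\dots,\Delta\}$ meets at least $|\cT|/(6(2+\log_2\Delta))$ of them in exactly one element.

Each $y'\in Y$ numbers its neighbors. A neighbor $y$ \emph{uses the slot} $(y',T)\in Y\times\cT$ if its number belongs to $T$. For finite nonempty $F$, at least $2|\cT||F|$ slots are used by exactly one member of $F$. Hence some $y\in F$ uses at least $2|\cT|$ slots which no other member uses.

Take a field $\F$ of order $2^b\geq\Delta|\cT|$. Each $y$ indexes its slots by distinct elements of $\F$. Attach to $y$ the space of polynomials over $\F$ of degree less than $2|\cT|$, and map each polynomial to its vector of values on the slots of $y$. A nonzero polynomial cannot vanish on $2|\cT|$ slots. So the sum of these maps is an injection from $\bigoplus_Y\F^{2|\cT|}$ to $\bigoplus_Y\F^{\cT}$. Regard it as a map of vector spaces over $\F_2$.
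\end{proof}

This construction may need a large input entropy. The next lemma removes that defect. It is a measured version of the additivity of uniform dimension for modules.

\begin{lemma}\label{lem:half}
Let $(I,J,f)$ be an independent system, and let $I=I_1\sqcup I_2$. There are a partition $J=J_1\sqcup J_2$ and independent systems on $(I_1,J_1)$ and $(I_2,J_2)$.
\end{lemma}

\begin{proof}
Let $f_j^1$ be the restriction of $f_j$ to $I_1$. Call a nonempty finite set $F\subset J$ a \emph{relation} if $\sum_{j\in F}f_j^1=0$. Go through the classes of Lemma~\ref{lem:grids}(c) in sequence. From each relation in the current class which contains no previously removed element, remove one element. Let $J_2$ consist of the removed elements. For $j\in J_2$, let $F_j$ be the relation from which $j$ was removed.

The remaining set $J_1$ contains no relation, so the vectors $f_j^1$, $j\in J_1$, are independent. The indicators of the sets $F_j$ are also independent. Indeed, in any finite subfamily, an element removed at the earliest step belongs to just one of the sets. Therefore the vectors $\sum_{i\in F_j}f_i$, $j\in J_2$, are independent. They are supported in $I_2$.
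\end{proof}

\begin{proposition}\label{prop:weak}
For every $s>0$, the extension $Z[s]$ factors onto $Z[\infty]$ over $Z$.
\end{proposition}

\begin{proof}
We may assume $s<\infty$. Start with Lemma~\ref{lem:double}, split $I$ into equal halves, and apply Lemma~\ref{lem:half}. One of the two new systems again satisfies $\iota(J)\geq2\iota(I)$. Repeating this, we find $a>0$ such that $Z[a2^{-k}]$ factors onto $Z[2a2^{-k}]$ for all $k\geq0$.

Every $s>0$ is a countable sum of numbers $a2^{-k}$, with repetitions allowed. By Lemma~\ref{lem:relative}, $Z[s]$ factors onto $Z[2s]$. Finally, $Z[s]$ is the fibre product of the extensions $Z[s2^{-k}]$, $k\geq1$, and each of them factors onto $Z[s]$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\B_t$ be the product of two free fibrewise Bernoulli actions of entropy $t/2$. These exist by Corollary~\ref{cor:exist}. Then $\B_t$ is free and satisfies (2). Both $\B_s\times\B_t$ and $\B_{s+t}$ are Bernoulli of entropy $s+t$, so Theorem~\ref{thm:iso} gives (1). In any family satisfying (1) and (2), the member of index $t$ is Bernoulli of entropy $t$. So the same theorem gives uniqueness.

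Proposition~\ref{prop:poisson} identifies $\B_\infty$ with the Poisson action, and $\B_\infty\cong\B_t\times\B_\infty$. This proves (3).

For (4), put $s=t/2$ and choose $p$ with $H(p)=s\,m(G/\Gamma)$. Let $Y$ be a free ergodic action of $\Gamma$. The induced action $Z=(G\times Y)/\Gamma$ is free and ergodic. It carries the grid $\Lambda([g,y])=g\Gamma$, of intensity $1/m(G/\Gamma)$. By (2), $Z\times\B_s\cong Z[\Lambda,p]$ over $Z$, and hence over $G/\Gamma$. Restricting to the fibre over the identity coset gives an isomorphism of $\Gamma$-actions
\begin{equation}\label{eq:lattice}
 Y\times\B_s|_\Gamma\cong Y\times p^\Gamma,
\end{equation}
where $p^\Gamma$ denotes the Bernoulli shift. Taking $Y=p^\Gamma$ shows that the free action $\B_s|_\Gamma$ is ergodic. So we may also take $Y=\B_s|_\Gamma$. The two cases of \eqref{eq:lattice} give
\[
 \B_t|_\Gamma\cong\B_s|_\Gamma\times\B_s|_\Gamma\cong\B_s|_\Gamma\times p^\Gamma\cong p^\Gamma\times p^\Gamma.
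\]
By \cite{Seward}, this is isomorphic to every Bernoulli shift of base entropy $t\,m(G/\Gamma)$.

For (5), the value of the entropy is given by Proposition~\ref{prop:entropy} when $t<\infty$, and by \cite[Theorem~5.2.5]{Singh} when $t=\infty$. Liu's theorem \cite[Theorem~1.1]{Liu} states that every nontrivial factor of the Poisson action of a noncompact lcsc sofic group has positive entropy, for every sofic approximation. By (3), it applies to every nontrivial factor of $\B_t$.

The first part of (6) follows from (1). If $G$ is nonamenable, Proposition~\ref{prop:weak} gives factor maps
\[
 \B_t\cong\B_{t/2}[t/2]\longrightarrow\B_{t/2}[\infty]\cong\B_\infty\longrightarrow\B_s.\qedhere
\]
\end{proof}

Corollary~\ref{cor:lattice} follows from (4) and Proposition~\ref{prop:examples}, since a group containing a lattice is unimodular.

\section{The role of the self-entropy hypothesis}

The hypothesis cannot be removed from Theorem~\ref{thm:main}, even for Lie groups.

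\begin{proposition}
Let $G=\mathbb T^2\rtimes_A\Z$, where $A\in\mathrm{SL}_2(\Z)$ is hyperbolic. No family of free actions of $G$ satisfies \textup{(1)} and \textup{(2)} of Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
The group is unimodular and $\Z$ is a lattice in it. Given such a family, the proof of (4) would produce free actions whose restrictions to $\Z$ have arbitrarily small Kolmogorov--Sinai entropy. But if $X$ is free, then $X\to X/\mathbb T^2$ is a principal bundle, and the generator of $\Z$ acts on its fibres by $A$ followed by translations. By the addition theorem for such skew products \cite{Thomas}, its entropy is at least $h(A)>0$.
\end{proof}

On the other hand, the hypothesis was used only to prove Corollary~\ref{cor:exist}. For groups acting on trees, that corollary has a direct proof.

\begin{proposition}
The conclusions of Theorem~\ref{thm:main} hold for every closed nondiscrete unimodular vertex-transitive group $G$ of automorphisms of a regular tree of finite degree at least three.
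\end{proposition}

\begin{proof}
Let $K$ be a vertex stabilizer, and let $X$ be a nontrivial independent labelling of the vertex set $G/K$, with law $p$. For a free action $Z$, a Borel transversal of the $K$-orbits defines a grid with one point in each coset $gK$. So $X$ is fibrewise Bernoulli of entropy $H(p)/m(K)$, which can be any number in $(0,\infty]$.

Fix a set of labels with probability strictly between $0$ and $1$. For distinct vertices $u$ and $v$, the spheres of radius $n$ about $u$ and $v$ contain equally many of these labels with probability tending to zero. So, almost surely, no automorphism preserving the labels takes $u$ to $v$. Hence $X$ is free.
\end{proof}

Our uniqueness theorem concerns Bernoulli actions as defined in Section~2. We do not prove that every free fibrewise Bernoulli action $X$ is Bernoulli, although $X\times\B_s$ is Bernoulli for every $s>0$. Nor do we prove that an action whose restriction to a lattice is a Bernoulli shift must be one of the $\B_t$.

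\appendix
\section{Groups of zero self-entropy}

\begin{proposition}\label{prop:examples}
A unimodular lcsc group $G$ has zero self-entropy in each of the following cases.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The identity component of $G$ is noncompact.
\item $G$ is a nonamenable closed subgroup of $\mathrm{GL}_n(k)$, where $k$ is a local field.
\item $G=G_1\times G_2$, where $G_1$ has zero self-entropy.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We first show that a noncompact connected Lie group contains an element $u$ which generates an infinite discrete subgroup and for which $\|\Ad u^j\|$ grows at most polynomially in $|j|$. If all eigenvalues of all $\Ad g$ have modulus one, take a nontrivial element of a closed subgroup isomorphic to $\R$. Otherwise, some $\Ad g$ contracts a nonzero vector $v$ of the Lie algebra. The conjugates of $\operatorname{ad}v$ then accumulate at zero, so $\operatorname{ad}v$ is nilpotent. It is nonzero, since otherwise $\Ad g$ would fix $v$. Take $u=\exp v$.

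Given $W$, fix a compact identity neighborhood $F_0$ and put $W_0=\bigcap_{f\in F_0}fWf^{-1}$. By the Gleason--Yamabe theorem, there are an open subgroup $G'$ and a compact normal subgroup $N$ of $G'$ such that $G'/N$ is a Lie group and $W_0$ contains the preimage of an identity neighborhood of $G'/N$. The identity component of $G'/N$ is noncompact. Let $\tilde u\in G'$ lift an element $u$ as above, and put
\[
 F=\bigcup_{0\leq j\leq R}\tilde u^jF_0.
\]
Then $m(F)\geq cR$ for some $c>0$. For large $R$, the set $\bigcap_{f\in F}fWf^{-1}$ contains the preimage of a ball of radius $R^{-C}$, with $C$ independent of $R$. Its measure is therefore at least $R^{-C'}$ for some constant $C'$. This gives \eqref{eq:SE}.

(b) By nonamenability, there is a compact symmetric identity neighborhood $K$ such that $m(K^R)$ grows exponentially. Elements of $F=K^R$ have matrix norm at most $e^{O(R)}$. Hence $\bigcap_{f\in F}fWf^{-1}$ contains
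\[
 G_r:=\{g\in G:\|g-1\|\leq r\}
\]
for some $r=e^{-O(R)}$. Covering $K$ by small matrix balls shows that it is covered by $r^{-O(1)}$ left translates of $G_r$. Thus $m(G_r)\geq e^{-O(R)}$, which gives \eqref{eq:SE}.

(c) Take $F=F_1\times F_2$, with $F_2$ a fixed compact identity neighborhood and $F_1$ given by \eqref{eq:SE} for $G_1$.
\end{proof}

\end{document}
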